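# Balanced routing of random calls in arbitrary networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calls arrive at a network in Poisson streams, occupy a route of at most $L$ links for a random time, and must be routed on arrival. We compare online routing with an ideal operator who may split calls and rearrange them at every instant. We show that, whatever the topology, capacities and traffic, an online algorithm matches the ideal blocking probability of every type of call to within $\varepsilon$, once the capacities are multiplied by $O(\ln L+\ln\ln(1/\varepsilon))$. The algorithm samples fewer than three routes per call on average. The dependence on $\varepsilon$ is optimal, and the dependence on $L$ is optimal up to a factor $\ln\ln L$.

Thus the doubly logarithmic behaviour known for the complete graph occurs in every network with routes of polylogarithmic length. We also deduce that online congestion minimisation on $m$ links, with i.i.d. requests from a known distribution, has competitive ratio $O(\ln L+\ln\ln m)$.

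## 1. Introduction

A network that carries calls must choose a route for each call when it arrives, and usually has to keep that route until the call ends. If calls in progress could be moved, which is known as *repacking* [12], a call would have to be refused only when no arrangement of the current demand fits. Practical schemes do not repack, and they look at only a few routes per call. How much extra capacity do they need in order to do as well?

For highly symmetric systems, the "power of two choices" [4] suggests that a doubly logarithmic factor is enough. In this paper we show that no symmetry is needed. We begin by recalling the symmetric case that motivates the work.

*The complete graph.* Luczak and McDiarmid [17] consider $n$ nodes, with calls between each pair arriving at a constant rate and lasting for exponential times; see also [1]. Each call samples $d\ge2$ two-link routes. If it takes the first route with room, then links need capacity of order $\ln n/\ln\ln n$ to avoid losses over polynomially long periods. If it takes the least loaded route, the capacity needed falls to $\ln\ln n/\ln d+O(1)$.

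They note that their results extend to dense networks, and leave aside sparse networks with longer routes. Irregularity is a further obstacle. Even when each call chooses between two single links, taking the less loaded one can be far from optimal [5].

### 1.1. Our model

There are $m$ links, and link $f$ has a positive integer capacity $C_f$. There are finitely many types of call. Type $\tau$ has a nonempty family $R_\tau$ of permitted *routes*, each a nonempty set of at most $L$ links. A lost call is said to take the *null route* $\emptyset$.

Calls of the different types arrive in independent Poisson processes with rates $\lambda_\tau>0$. Durations are i.i.d. with mean 1, and exceed $u$ with probability at most $e^{1-u}$. Both exponential and constant durations qualify. The network starts empty.

An *online algorithm* gives each arriving call a route with spare capacity on every link, or loses it. It knows the network and the rates, and it may randomise. It learns a duration only when the call ends, and it never moves or interrupts a call.

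Our benchmark is much more powerful. Let $S$ be a random set containing $\mathrm{Po}(\lambda_\tau)$ calls of type $\tau$, independently for each $\tau$. A *packing rule* looks at the whole of $S$, and possibly at further randomness. It gives each call $c\in S$ of type $\tau$ a probability distribution $z_c$ on $R_\tau\cup\{\emptyset\}$, subject to
$$\sum_{c\in S}z_c(\{r:f\in r\})\le C_f\qquad\text{for every link }f.$$
The rule is *integral* if every $z_c$ is a point mass. Its *route distributions* and *blocking probabilities* are
$$x_\tau=\frac1{\lambda_\tau}\,\mathbb E\sum_{c\in S\text{ of type }\tau}z_c,\qquad \beta_\tau=x_\tau(\emptyset).$$

If no calls were lost, those in progress in equilibrium would have the law of $S$. So every stationary way of running the network defines a packing rule, even if it foresees the future and splits, moves or interrupts calls. Then $\beta_\tau$ is the proportion of type $\tau$ traffic that it fails to carry.

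### 1.2. Our results

**Theorem 1.1.** *There is an absolute constant $K$ such that the following holds. Take any network as above, any packing rule for it, and any $0<\varepsilon\le1/10$. Let*
$$\kappa=\lceil K(\ln L+\ln\ln(1/\varepsilon))\rceil.$$
*With capacities $\kappa C_f$, there is an online algorithm under which a call of any type $\tau$, arriving at any time, is lost with probability at most $\beta_\tau+\varepsilon$. The algorithm uses the packing rule only through independent samples from the distributions $x_\tau$, and it draws fewer than three samples per call on average.*

The size of the network does not appear in $\kappa$. Suppose that the total arrival rate is polynomial in $m$ and that $L\le(\ln m)^{O(1)}$. Then a factor $O(\ln\ln m)$ suffices to lose, in expectation, at most $o(1)$ more calls than optimal repacking over an interval of polynomial length.

For a sparse example, let each node of the $d$-dimensional hypercube call uniformly random destinations at a constant rate, and put $n=2^d$. Split each call equally among $d$ edge-disjoint paths of length at most $d+2$, and average over the symmetries of the cube. The load of a link is then compound Poisson, with bounded mean and jumps at most $1/d$. Hence a large constant capacity makes each $\beta_\tau$ smaller than any given negative power of $n$, and capacity $O(\ln\ln n)$ suffices online.

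Next we consider calls that never end and must all be routed.

**Theorem 1.2.** *Suppose that $M$ calls arrive one at a time at a network with $m\ge16$ links, and that their types are i.i.d. from a known distribution. Let $\mathrm{OPT}$ be the least possible maximum link load for these calls. There is an online algorithm that routes all of them with expected maximum load*
$$O(\ln L+\ln\ln m)\cdot\mathbb E\,\mathrm{OPT},$$
*where the implied constant is absolute.*

The last theorem gives lower bounds. Part (a) also shows that the doubly logarithmic term must multiply the capacities: adding it to them is not enough.

**Theorem 1.3.** *There is an absolute constant $c_0>0$ such that the following hold with exponential durations.*

*(a) Let $\varepsilon$ be sufficiently small, and let $C\le\sqrt{\ln(1/\varepsilon)}$ be a positive integer. There is a network with $L=1$, two routes per type, at most $\varepsilon^{-5}$ links and all capacities at least $C$, which has an integral packing rule with every $\beta_\tau\le\varepsilon$. Any online algorithm for it with capacities $\kappa C_f$ and loss probabilities at most $2\varepsilon$ has $\kappa\ge c_0\ln\ln(1/\varepsilon)$.*

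*(b) Let $L$ be sufficiently large. There is a network with unit capacities and routes of at most $L$ links, which has an integral packing rule with every $\beta_\tau\le1/L$. Any online algorithm for it with capacities at most $c_0\ln L/\ln\ln L$ loses at least a quarter of the calls on average.*

Thus the order of $\kappa$ in Theorem 1.1 is best possible whenever $L\le(\ln(1/\varepsilon))^{O(1)}$.

The closest earlier result is due to Bansal, Prabhu, Singla and Sundaram [5]. They prove Theorem 1.2 when each call is a uniformly random edge of a known graph and must be assigned to one of its two ends. Regular graphs had been treated by Kenthapadi and Panigrahy [13]. In these works a call occupies a single resource and never leaves.

For longer routes, Cole et al. [7] obtain doubly logarithmic congestion in networks related to the butterfly. Kamath, Palmon and Plotkin [11] come close to the optimal rejection ratio in general networks with Poisson traffic, but they need capacities that are large compared with the logarithm of the network size. Some randomness in the traffic is essential: when an adversary controls arrivals and departures, the competitive ratio is $\Omega(\sqrt m)$ even for $L=1$ [3].

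Several ingredients of our algorithm are borrowed. Exponential link prices come from [2], sampling from an offline solution from [18], and an adaptive number of choices from [8]. Treating the rare failures of a random assignment within small clusters is Beck's idea [6], and it is used in online load balancing in [5, 15, 16]. Doubly exponential scales also occur in [5]. The example for Theorem 1.3(a) builds on the unbalanced bipartite graphs of [5, 13].

### 1.3. Some notation

For a vector $y$ indexed by the links and a route $r$, write $y(r)=\sum_{f\in r}y(f)$. The letters $s$ and $t$ denote times, and $t-$ refers to the state just before time $t$. We ignore the null event that an arrival coincides with another arrival or a departure. The loss probability at time $t$ is that of a call inserted at time $t$, independently of the past.

### 1.4. Overview of the proofs

Section 2 extracts the one property of packing rules that we need beyond their mean loads. For any link prices with sum at most 1, the cheapest of $D$ samples from $x_\tau$ satisfies an exponential moment bound with exponent of order $\ln D$.

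Section 3 describes and analyses the algorithm. Most calls simply take a random route. Congested links are gathered into clusters, each with its own prices, and a call that meets congestion takes the cheapest route from a list.

A list of length $D$ can increase the traffic on a link by a factor $D$, so long lists must be rare. Each link therefore has a level, which governs the length of the lists. A link is promoted when its cluster has been unusually expensive since the link last joined it or changed level. A deterministic argument shows that loads are logarithmic in the size of the cluster, even though calls depart. A weighted count of clusters then shows that large clusters and high levels are unlikely.

Theorems 1.1 and 1.2 are deduced in Section 4, and Theorem 1.3 is proved in Section 5. Section 6 lists some questions that remain open.

## 2. Preliminary results

### 2.1. Unit capacities

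Replace each link $f$ by $C_f$ links of capacity 1. Replace each route by all the ways of choosing one copy of each of its links, and divide $z_c(r)$ equally among these choices. This gives a packing rule with the same $L$ and the same $\beta_\tau$. Capacity $\kappa$ on every copy amounts to capacity $\kappa C_f$ on $f$.

So in proving Theorem 1.1 we assume that every $C_f=1$. In particular,
$$\sum_\tau\lambda_\tau\,x_\tau(\{r:f\in r\})\le1\qquad\text{for every link }f.\tag{2.1}$$

### 2.2. The cheapest of many routes

**Lemma 2.1.** *Let $y\ge0$ satisfy $\sum_fy(f)\le1$. Let $D\ge4^8$ be an integer, and put $\theta=\frac18\ln D$. Let $r^*_\tau$ minimise $y(r)$ among $D$ independent samples from $x_\tau$. Then*
$$\sum_\tau\lambda_\tau\,\mathbb E\big[e^{\theta y(r^*_\tau)}-1\big]\le\tfrac12\ln D.$$

*Proof.* Put $u=D^{-1/2}$. Let $d_\tau\in[0,1]$ be the least number such that $x_\tau(y(r)\le d_\tau)\ge u$, so that $x_\tau(y(r)<d_\tau)<u$. Write $d_c=d_\tau$ for a call $c$ of type $\tau$, and let $Y=\sum_{c\in S}d_c$.

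The capacity constraints give $\sum_c\sum_rz_c(r)y(r)\le1$. Hence
$$Y\le1+Y',\qquad\text{where }Y'=\sum_{c\in S}d_c\,z_c(y(r)<d_c).$$
Since $\mathbb EY'\le u\,\mathbb EY$, we get $\mathbb EY\le2$, and then $\mathbb P(Y\ge2)\le\mathbb EY'\le2u$.

Now $Y$ is the value at time 1 of a compound Poisson process with jumps at most 1. Restarting the process whenever it has gained at least 2, as in the argument of Hoffmann-Jørgensen [9], gives $\mathbb P(Y\ge3k)\le(2u)^k$. Since $2ue^{3\theta}=2D^{-1/8}\le\frac12$, it follows that
$$\sum_\tau\lambda_\tau(e^{\theta d_\tau}-1)=\ln\mathbb Ee^{\theta Y}\le\ln\sum_{k\ge0}e^{3\theta(k+1)}(2u)^k\le3\theta+\ln2.$$

This bounds the contribution of the events $y(r^*_\tau)\le d_\tau$. If instead $y(r^*_\tau)>d_\tau$, then the last $D-1$ samples all cost more than $d_\tau$. This has probability at most $(1-u)^{D-1}$ and is independent of the first sample $r_1$. Also $e^{\theta y(r^*_\tau)}-1\le e^\theta y(r_1)$. By (2.1), the remaining contribution is therefore at most $e^\theta(1-u)^{D-1}<0.1$. Finally, $3\theta+\ln2+0.1\le4\theta$. ∎

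### 2.3. Poisson configurations

Let $\Omega$ carry a finite nonatomic measure $dc$. Define a measure $\Lambda$ on the finite subsets of $\Omega$ by
$$\int F\,d\Lambda=\sum_{k\ge0}\frac1{k!}\int F(\{c_1,\dots,c_k\})\,dc_1\cdots dc_k.$$
Every function bounded by an exponential in the number of points is $\Lambda$-integrable. For $F\ge0$, the definition gives
$$\int\sum_{B\subseteq A}F(B,A\setminus B)\,\Lambda(dA)=\iint F(B,B')\,\Lambda(dB)\,\Lambda(dB').\tag{2.2}$$
If $\Pi$ is a Poisson process with intensity $dc$, then the multivariate Mecke equation [14, Theorem 4.4] states that
$$\mathbb E\sum_{A\subseteq\Pi}F(A,\Pi\setminus A)=\int\mathbb EF(A,\Pi)\,\Lambda(dA).\tag{2.3}$$

## 3. Clusters, levels and prices

Let $N$ be the least integer with $N\ge\max\{L,\ln(1/\varepsilon),N_0\}$. Here $N_0$ is an absolute constant, large enough for the numerical inequalities below. Put
$$W=N^2,\qquad h=\lceil100\ln N\rceil,\qquad J=\lceil\log_2N\rceil,\qquad\gamma=\tfrac1{3000},$$
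$$b_j=2^j\ln N,\qquad D_j=e^{b_j}.$$
Thus $D_0=N$, $D_{j+1}=D_j^2$ and $e^N\le D_J\le N^{2N}$.

Throughout this section, links have unlimited capacity and we consider only calls arriving in $[0,W)$.

### 3.1. The algorithm

*Marks.* A call of type $\tau$ has a *primary route*. This is a sample from $x_\tau$, replaced by a second sample if the first is null. For each pair $(k,j)$ with $0\le k\le2J$ and $1\le j\le J$, the call also has a *list* $(k,j)$ of $D_j$ samples from $x_\tau$. All samples are independent, and they are drawn only when needed.

The type, duration, primary route and lists form the *mark* of the call. The calls form a Poisson process on the space $\Omega$ of times and marks, with an intensity that we write as $dt\otimes\nu$.

Let $\Gamma_j(c)$ be the set of links that occur in the primary route of $c$ or in one of its lists $(k,i)$ with $i\le j$. There are at most $N-2$ lists, so (2.1) gives
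$$|\Gamma_j(c)|\le N^2D_j,\qquad\nu(f\in\Gamma_j)\le ND_j,\qquad\nu(f\text{ is on the primary route})\le2.\tag{3.1}$$

*State.* Each call will be either *direct* or an *overflow call*. Certain sets of $h$ direct calls will be called *seeds*. The algorithm maintains disjoint *clusters*, each consisting of some seeds, some overflow calls and some links. If a cluster $A$ has $n(A)$ seeds, its *rank* is $\min\{\lfloor\log_2n(A)\rfloor,2J\}$.

Each link $f$ has a *level* $\ell(f)\in\{0,\dots,J\}$, which never decreases. A link may also become *hot*, and then it stays hot. Initially there are no clusters or hot links, and all levels are 0.

The *price* of a link is
$$\pi(f)=(1+\gamma)^{\text{number of overflow calls in progress on }f}.$$
For a cluster $A$ and $1\le j\le J$, define $y^{A,j}$ by restricting $\pi$ to the links of $A$ of level at most $\min\{j,J-1\}$ and normalising to sum 1. If there are no such links, put $y^{A,j}=0$.

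The *proposal* of $A$ at level $j$ for a call $c$ is the first route $r$ in the list $(\operatorname{rank}A,j)$ that minimises $y^{A,j}(r)$. The *charge* of this proposal is
$$\chi(A,j,c)=\tfrac18\,b_j\,y^{A,j}(r).$$

The steps below give each overflow call a level and a charge, and they sometimes *reset* a link. The *account* $X(f)$ of a link in a cluster is the total charge of those overflow calls that joined its cluster strictly after its last reset, have level at most $\ell(f)+1$, and are still in progress.

*Steps.* An arriving call $c$ is handled as follows.

1. If its primary route has no hot link, then $c$ is direct and takes that route. If no link of the route now carries $h$ direct calls, stop. Otherwise take the first such link, in a fixed order. The $h$ direct calls on it form a seed. Let $V$ be the union of their routes. Make the links of $V$ hot, *lift* those of level 0 to level 1, and go to step 3.

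2. If its primary route has a hot link, then $c$ is an overflow call. Start with $V$ equal to the primary route, and repeat the following.

   Let $j$ be the greatest level in $V$. Let $A$ be a cluster of greatest rank meeting $V$, with ties broken by the order of the links. Add to $V$ the links of the proposal of $A$ at level $j$.

   End the repetition when a proposal increases neither the greatest level nor the greatest rank. The call takes this last proposal as its route, together with its level $j$ and its charge. Lift to level $j-1$ all links of the route whose level is lower than $j-1$.

3. Merge into one cluster the new seed or overflow call, the links of $V$, and all clusters meeting $V$. If any old clusters are merged, one of greatest rank is the *leader*. After step 2, the leader is the cluster that made the last proposal. After step 1, ties are broken by the order of the links. Reset every link of the new cluster that has just been lifted or did not belong to the leader.

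4. *Promote* by one level, and reset, every link of the new cluster with $\ell(f)<J$ and $X(f)\ge40b_{\ell(f)}$.

We record some immediate properties. A link that reaches $h$ direct calls becomes hot, so no link carries more than $h$ of them. Seeds are disjoint, because the link on which a seed forms was not hot before. Links outside clusters have level 0 and price 1. Between arrivals,
$$X(f)<40b_{\ell(f)}\qquad\text{whenever }\ell(f)<J.\tag{3.2}$$

Step 2 uses each list at most once, so $|V|\le N^2$ in both steps 1 and 2. Let $v(A)$ be the number of links of $A$, and define the *size* of $A$ by
$$\|A\|=n(A)+N^{-5}\cdot(\text{number of overflow calls of }A).$$
Then
$$v(A)\le N^7\|A\|,\qquad\text{and $A$ has at most }N^2\|A\|\text{ hot links.}\tag{3.3}$$

Finally, the first link of level $j$ to enter $V$ in step 2 lies on the primary route or on a proposal of lower level. This gives the following property.

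$(*)$ *Before a proposal for $c$ is made at level $j$, the set $V$ contains a link of level $j$ that belongs to $\Gamma_{j-1}(c)$. After the proposal is made, $V\subseteq\Gamma_j(c)$.*

### 3.2. Loads in a small cluster

The next lemma holds for every sequence of arrivals and departures.

**Lemma 3.1.** *If a link $f$ with $\ell(f)<J$ lies in a cluster $A$ with $n(A)\le N^2$, then $\pi(f)\le2^Jv(A)n(A)$.*

*Proof.* Say that an overflow call *pays* $\gamma\pi(f)$ to each link $f$ of its route, at the price just before its arrival. Let $\hat\pi(f)$ be 1 plus the payments to $f$ by calls still in progress. The $i$th oldest of these calls paid at least $\gamma(1+\gamma)^{i-1}$, so $\pi(f)\le\hat\pi(f)$.

Put $Q(A)=2^{\operatorname{rank}A+1}v(A)$. It suffices to show that, whenever $n(A)\le N^2$ and $0\le j<J$,
$$\sum_{f\in A:\ \ell(f)\le j}\hat\pi(f)\le2^jQ(A).\tag{3.4}$$
Departures only reduce the left side, so we use induction over arrivals. Fix $A$ and $j$ at a time $t$ just after an arrival, and let $G$ be the set of links in the sum.

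The *line* of $A$ consists of $A$, its leader, the leader of that cluster, and so on. Let $e(f)$ be the time at which $f$ entered the line. The link is reset at time $e(f)$, and afterwards only when its level rises.

*Payments up to entry.* Each link of $G$ entered the line either from outside all clusters or from a cluster $B$ that was not the leader. In the second case the leader had rank at least that of $B$, so $\operatorname{rank}B\le\operatorname{rank}A-1$. (The cap on ranks has no effect, since $n(A)\le N^2$.)

By induction, the links of $G$ that came from $B$ had total $\hat\pi$ at most $2^{j+\operatorname{rank}A}v(B)$ just before entry. The call that caused the merger multiplies this by at most $1+\gamma$. So the terms 1 and the payments made up to the times $e(f)$ contribute at most
$$\tfrac12(1+\gamma)\,2^jQ(A)\tag{3.5}$$
to the left side of (3.4).

*Payments after entry.* For $\ell<J$ and $s\le t$, let $\mathcal P(\ell,s)$ be the set of overflow calls $c$ such that

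- $c$ has arrived by time $s$ and is in progress at time $t$, and
- the route of $c$ contains a link that entered the line before $c$ arrived and has level at most $\ell$ at time $s$.

Define $\mathcal P(\ell,s-)$ in the same way. The leader at the arrival of each such call was a cluster of the line. Each such call has level at most $\ell+1$, because of the lifting in step 2. We claim that
$$\text{the total charge of }\mathcal P(\ell,s)\text{ is at most }41(b_0+\dots+b_\ell).\tag{3.6}$$

We use induction on $\ell$, starting from $\mathcal P(-1,s)=\emptyset$. If the line has no link of level $\ell$ at time $s$, then $\mathcal P(\ell,s)=\mathcal P(\ell-1,s)$. Otherwise, among its links of level $\ell$, let $g$ be one whose last reset was earliest, say at time $\sigma$. Divide $\mathcal P(\ell,s)$ into three parts.

- The calls that arrived after $\sigma$ are all counted in $X(g)$ at time $s$. By (3.2), their total charge is less than $40b_\ell$.
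- A call that arrived at time $\sigma$ has charge at most $b_{\ell+1}/8\le b_\ell$.
- Suppose that $c$ arrived before $\sigma$, and let $f$ be a link as in the definition, so that $e(f)<\sigma$. If $f$ has level $\ell$ at time $s$, then its last reset was at time $\sigma$ or later, and so was caused by a rise in level. In every case $f$ had level at most $\ell-1$ just before $\sigma$. Hence $c\in\mathcal P(\ell-1,\sigma-)$.

This proves (3.6).

Now take a call in $\mathcal P(j,t)$ with level $i$, charge $\chi$, route $r$ and leader $A'$. Just before its arrival, the links of $r\cap G\cap A'$ had level at most $\min\{i,J-1\}$, so they were in the support of $y^{A',i}$. By induction, the normalising sum of $y^{A',i}$ was at most $2^iQ(A)$. The call therefore paid these links at most
$$\gamma\,y^{A',i}(r)\,2^iQ(A)=\frac{8\gamma\chi\,Q(A)}{\ln N}.$$
By (3.6), the charges in $\mathcal P(j,t)$ sum to at most $82\cdot2^j\ln N$. So payments after entry contribute at most $656\gamma\,2^jQ(A)<\frac14\,2^jQ(A)$. Together with (3.5), this gives (3.4). ∎

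### 3.3. Clusters in isolation

From now on we identify a cluster with its set of calls, while still writing $f\in A$ for its links.

Let $\mathcal C_t$ be the family of nonempty finite sets $A\subseteq\Omega$, with arrival times at most $t$, such that running the algorithm on $A$ alone puts all its calls in one cluster. The links, levels, prices and accounts of $A$ are those in this run. Let $U_t(A)\subseteq\Omega$ be the set of possible calls that arrive at some time $s\le t$ and whose primary route contains a link that is hot just before $s$ in this run.

**Lemma 3.2.** *Run the algorithm on a finite set $\Pi$, and let $A$ be a cluster at time $t$. Then $A\in\mathcal C_t$, the run on $A$ alone gives $A$ the same history, and no call of $\Pi\setminus A$ lies in $U_t(A)$.*

*Proof.* We check, by induction over arrivals up to time $t$, that the clusters of the run on $A$ are exactly those clusters of the run on $\Pi$ that are contained in $A$, in the same states.

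A call outside $A$ does not alter these clusters, since it would then join them. An overflow call in $A$ meets only clusters contained in $A$, so it is treated identically in the two runs.

A direct call in $A$ is also direct in the smaller run, where the numbers of direct calls on links are no greater. So if it completes no seed in the larger run, it completes none in the smaller. If it does complete a seed, then that seed lies in $A$, and the same link is chosen in both runs. This completes the induction.

Finally, any call of $\Pi$ in $U_t(A)$ overflows and joins a cluster contained in $A$. ∎

For a measurable set $\Theta\subseteq\Omega$, write $|\Theta|$ for its intensity, and define the measure
$$\mu_t^\Theta(dA)=\mathbb I_{\{A\in\mathcal C_t,\ A\subseteq\Theta\}}\;e^{-|U_t(A)\cap\Theta|}\,\Lambda(dA).$$
By Lemma 3.2 and (2.3), for every $F\ge0$,
$$\mathbb E\sum_{\text{clusters }A\text{ at time }t}F(A)\le\int F\,d\mu_t^\Omega.\tag{3.7}$$

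We next give a weight to each link $f$ of a cluster $A$. Let $\ell=\ell(f)$. For $i=0,\dots,W-1$, define $X_i(f)$ like the account $X(f)$, but counting the calls whose lifetime meets $[i,i+1]$ instead of those in progress. Thus $X(f)\le X_{\lfloor t\rfloor}(f)$ at time $t$.

Let $q_i(s)$ be the probability that the lifetime of a call arriving at time $s$ meets $[i,i+1]$. Durations have mean 1, so $\int_{\mathbb R}q_i=2$. Put
$$w_t(A,f)=\frac{D_\ell^{20}}W\sum_{i=0}^{W-1}\exp\Big(X_i(f)+4b_\ell\int_t^Wq_i(s)\,ds\Big).$$
Then
$$w_t\ge D_\ell^{20}\quad\text{always},\qquad w_t\le D_\ell^{28}\quad\text{just after a reset}.\tag{3.8}$$

For any possible call $c$ arriving at time $t$, let $\bar\chi$ be the maximum of $\chi(A,j,c)$ over $1\le j\le\min\{\ell+1,J\}$. Define $w_t^+(A,f,c)\ge w_t(A,f)$ by adding $\bar\chi$ to $X_i(f)$ for each $i$ such that the lifetime of $c$ meets $[i,i+1]$. Let
$$\Delta_t(A,f)=\int(w_t^+-w_t)\,d\nu.$$

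**Lemma 3.3.** *(a) For almost every $t$, we have $\partial_tw_t\le-2\Delta_t$.*

*(b) Suppose that an overflow call $c$ at time $t$ merges $A$ into a new cluster and does not lift $f$. Then the new weight of $f$ is at most $w_t^+(A,f,c)$, whatever other clusters are involved.*

*Proof.* By Lemma 2.1,
$$\int(e^{\bar\chi}-1)\,d\nu\le\tfrac12(b_1+\dots+b_{\ell+1})\le2b_\ell.$$
The duration of a call is independent of the rest of its mark. So the $i$th term of $w_t$ contributes at most $2b_\ell q_i(t)$ times itself to $\Delta_t$, while it contributes $-4b_\ell q_i(t)$ times itself to $\partial_tw_t$. This proves (a).

For (b), if $A$ is not the leader, then $f$ is reset at the same level and its weight does not increase. If $A$ is the leader, then the weight before step 4 is at most $w_t^+$. If $f$ is then promoted, that weight was at least $D_\ell^{60}/W\ge D_\ell^{58}$, while the new weight is at most $D_{\ell+1}^{28}=D_\ell^{56}$. ∎

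### 3.4. Sizes and levels

Let $\alpha(t)=2-t/W$, and define
$$\varphi_t(A,f)=e^{\alpha(t)\|A\|}\,w_t(A,f),\qquad Z(t)=\sup_{\Theta,f}\int_{A\ni f}\varphi_t(A,f)\,\mu_t^\Theta(dA).$$

We take the supremum over $\Theta$ so that we can integrate over several clusters in succession. Suppose that $A_1,\dots,A_k\subseteq\Theta$ are distinct clusters of one run at time $t$. By Lemma 3.2, each of them avoids the sets $U_t$ of the others. Hence, on such tuples,
$$e^{-|\bigcup_iU_t(A_i)\cap\Theta|}\prod_i\Lambda(dA_i)=\prod_i\mu_t^{\Theta_i}(dA_i),\qquad\Theta_i=\Theta\setminus\bigcup_{i'<i}U_t(A_{i'}).\tag{3.9}$$
This is valid for any ordering of the clusters.

A *search* is a deterministic procedure that inspects links one at a time, choosing each in the light of what it has seen. On inspecting a link it learns the cluster containing that link, if there is one. Its *outcome* is the sequence $(A_1,\dots,A_k)$ of new clusters that it finds.

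**Lemma 3.4.** *Consider a search that inspects at most $q$ links. The integral of $\prod_ie^{\alpha(t)\|A_i\|}$ over its possible outcomes, taken against the right side of (3.9) and summed over $k\ge0$, is at most $(1+Z(t))^q$.*

*Proof.* We use induction on $q$, for all $\Theta$ at once. The outcomes in which the first link yields no new cluster contribute at most $(1+Z(t))^{q-1}$. In the other outcomes, $A_1$ contains that link, and given $A_1$ the remaining integral is at most $(1+Z(t))^{q-1}$. Since $w_t\ge1$, integrating over $A_1$ gives a factor at most $Z(t)$. ∎

The following lemma is the main step.

**Lemma 3.5.** *For all $0\le t<W$, we have $Z(t)\le N^{-40}$. Consequently, at any such time, for every link $f$ and every $j\ge1$,*
$$\mathbb P(\ell(f)=j)\le D_j^{-20},\qquad\mathbb P(f\text{ lies in a cluster of size}>N^2)\le e^{-N^2}.\tag{3.10}$$

*Proof.* The bounds (3.10) follow from the first assertion, (3.7) and (3.8).

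Fix $\Theta$ and $f$, and let $I(t)$ be the integral in the definition of $Z(t)$. Let $u_t(B)$ be the $\nu$-measure of the calls at time $t$ that lie in $\Theta$ and whose primary route contains a hot link of $B$. By (3.1) and (3.3), $u_t(B)\le2N^2\|B\|$.

For each $A$, write $\varphi_t(A,f)e^{-|U_t(A)\cap\Theta|}$ as its value at the last arrival time of $A$ plus the integral of its derivative since then. Integrating over $A$ shows that $I(0)=0$ and, for almost every $t$,
$$I'(t)=\Psi(t)+\int_{B\ni f}\big(\partial_t\varphi_t-u_t\varphi_t\big)\,\mu_t^\Theta(dB).\tag{3.11}$$
Here $\Psi(t)$ is the integral of $\varphi_t(A,f)e^{-|U_t(A)\cap\Theta|}$ against $\nu(dc)\,\Lambda(dA')$. It is taken over those $A=A'\cup\{c\}\subseteq\Theta$ in $\mathcal C_t$ that contain the link $f$ and whose last call $c$ arrives at time $t$.

All the integrands are bounded by an exponential in the number of calls, with constants depending only on the network and $N$. So $I$ is Lipschitz, uniformly in $\Theta$ and $f$, and $Z$ is continuous. It therefore suffices to prove that
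$$I'(t)\le9N^{-44}\qquad\text{for almost every $t$ with }Z(t)\le N^{-40}.\tag{3.12}$$
Indeed, $Z$ is then at most $9N^{-42}$ up to the first time it reaches $N^{-40}$, so there is no such time.

Fix such a $t$ and drop it from the notation. The set $A'$ consists of the clusters that $c$ merges, together with $h-1$ further calls if $c$ completes a seed. The set $U(A)$ is the union of the sets $U$ of these clusters. By (2.2) and (3.9), we may integrate over the clusters in any convenient order.

For a fixed overflow call $c$, step 2 is a search that inspects at most $N^2$ links, because a proposal depends only on $c$ and the proposing cluster. We shall first integrate over one or two distinguished clusters, and then apply Lemma 3.4 to the rest. The remaining clusters and the call $c$ together contribute a factor at most
$$\xi:=e^{2N^{-5}}(1+Z)^{N^2}\le1+3N^{-5}.$$

Let $B$ be the cluster containing $f$ just before $c$ arrives, if there is one. We divide $\Psi$ into four cases. A bound *relative to $B$* is to be multiplied by $e^{\alpha\|B\|}$ and integrated against $\mu^\Theta(dB)$ over $B\ni f$. In such bounds, $w$, $w^+$ and $\Delta$ refer to $(B,f)$.

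*Case 1: $c$ overflows, $B$ exists, $f$ is not lifted, and the primary route contains a hot link of $B$.* By Lemma 3.3(b), the contribution relative to $B$ is at most
$$\xi\,(u(B)w+\Delta)\le u(B)w+6N^{-3}\|B\|w+\xi\Delta.$$

*Case 2: $c$ overflows, $B$ exists, $f$ is not lifted, and the primary route contains no hot link of $B$.* We claim that there are $j\ge1$ and a link $g\in\Gamma_{j-1}(c)$ such that $g$ has level $j$, $g\notin B$, and $\Gamma_j(c)$ meets $B$. If the primary route meets $B$, take for $g$ any hot link on that route. Otherwise, apply $(*)$ to the first proposal that meets $B$.

Given $B$, $c$, $j$ and $g$, the integral over the cluster of $g$ is at most $ZD_j^{-20}$, by (3.8). By (3.1), there are at most $N^2D_{j-1}$ choices of $g$, and the calls for which $\Gamma_j(c)$ meets $B$ have $\nu$-measure at most $ND_jv(B)$. So the contribution relative to $B$ is at most
$$\sum_{j\ge1}\xi\,N^2D_{j-1}\,ZD_j^{-20}\,\big(ND_jv(B)w+\Delta\big)\le Z\big(v(B)w+\Delta\big)\le N^{-33}\|B\|w+N^{-40}\Delta.$$

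*Case 3: $c$ overflows, and either $B$ does not exist or $f$ is lifted.* Let $j$ be the level of $c$. By $(*)$, we have $f\in\Gamma_j(c)$, and some $g\in\Gamma_{j-1}(c)$ has level $j$. The link $f$ is reset at a level at most $j-1$, so its new weight is at most $D_{j-1}^{28}$.

We integrate over $c$, then over the cluster of $g$, and then over the other clusters. The total contribution is at most
$$\sum_{j\ge1}ND_j\cdot N^2D_{j-1}\cdot ZD_j^{-20}\cdot\xi D_{j-1}^{28}=\xi ZN^3\sum_{j\ge1}D_{j-1}^{-9}\le2N^{-46}.$$

*Case 4: $c$ completes a seed.* The $h$ calls of the seed are in progress at time $t$, and their primary routes share a link. Since durations have mean 1, the calls in progress whose primary route contains a given link have intensity at most 2.

To form a seed whose routes contain a given link $g$, choose which of its calls contains $g$, then the shared link on that call's route, and then the other calls. Such seeds therefore have measure at most
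$$\frac{h\cdot2L\cdot2^{h-1}}{(h-1)!}\le N^{-100}.$$

The seed and the clusters other than $B$ contribute a factor at most $e^2(1+Z)^{N^2}\le8$. If $B$ exists and $f$ is not lifted, then the seed meets $B$ and the weight of $f$ does not increase. The contribution relative to $B$ is then at most
$$8N^{-100}v(B)w\le8N^{-93}\|B\|w.$$
Otherwise $f$ lies on a route of the seed and has new weight at most $D_1^{28}=N^{56}$. Applying Lemma 3.4 to all the merged clusters, we find that the total contribution is at most $8N^{-44}$.

It remains to add up. By Lemma 3.3(a), the last term of (3.11), relative to $B$, is at most
$$-N^{-2}\|B\|w-2\Delta-u(B)w.$$
This outweighs the sum of all the contributions relative to $B$. What is left is at most $2N^{-46}+8N^{-44}$, which proves (3.12). ∎

## 4. Proof of Theorems 1.1 and 1.2

### 4.1. Calls that end

Divide time into windows of length $W$, and run a fresh copy of the algorithm of Section 3 on the calls of each window. Call the resulting routes and loads *virtual*. Let
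$$H=h+\lceil\log_{1+\gamma}(2N^{12})\rceil=O(\ln L+\ln\ln(1/\varepsilon)),$$
and give every link capacity $2H+1$.

A call takes its virtual route if that route is not null and has room on every link. Otherwise the call is lost, but it stays in the virtual system for a simulated duration. Real loads never exceed virtual loads.

Fix a link $f$ and a time $t$. By Lemma 3.1 and (3.3), one window puts virtual load at most $H$ on $f$, unless in that window $f$ reaches level $J$ or lies in a cluster of size greater than $N^2$. We apply (3.10) to the current window and to the previous one.

Calls from earlier windows have lasted for time at least $W$. Their routes lie in their sets $\Gamma_J$, so by (3.1) the expected number of them on $f$ is at most $ND_Je^{1-W}$. Hence the virtual load of $f$ just before time $t$ exceeds $2H$ with probability at most
$$2\big(D_J^{-20}+e^{-N^2}\big)+ND_Je^{1-N^2}\le3D_J^{-20}.$$

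Now let a call $c$ of type $\tau$ arrive at time $t$. Its mark is independent of the past, and its virtual route lies in $\Gamma_J(c)$. So it is lost for lack of room with probability at most
$$N^2D_J\cdot3D_J^{-20}\le e^{-N}\le\varepsilon.$$

It remains to consider null virtual routes. By $(*)$, (3.1) and (3.10), given the mark of $c$, a proposal is made at level $j$ with probability at most $p_j=N^2D_{j-1}D_j^{-20}$. The lists of level $j$ contain at most $ND_j$ samples, and
$$\sum_{j\ge1}ND_jp_j\le\tfrac12.$$
In particular, the expected number of samples drawn for $c$ is at most $2+\frac12$.

The primary route is null with probability $\beta_\tau^2$. If it is not null, then the virtual route is null only if, for some $j$, a proposal is made at level $j$ and a list of level $j$ contains $\emptyset$. So the virtual route is null with probability at most
$$\beta_\tau^2+(1-\beta_\tau^2)\sum_{j\ge1}ND_j\beta_\tau p_j\le\beta_\tau^2+(1-\beta_\tau)\beta_\tau=\beta_\tau.$$
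This proves Theorem 1.1. ∎

### 4.2. Calls that never end

We use Talagrand's two-point inequality [19, Theorem 3.1.1]. Let $\mathcal A$ be an event in a product of $M$ probability spaces. Let $\rho(\omega)$ be the minimum, over $a,a'\in\mathcal A$, of the number of coordinates $i$ with $\omega_i\notin\{a_i,a_i'\}$. Then $\mathbb E\,2^\rho\le\mathbb P(\mathcal A)^{-2}$.

Let $C=\lceil2\,\mathbb E\,\mathrm{OPT}\rceil$, and let $\mathcal A$ be the set of sequences of $M$ types with $\mathrm{OPT}\le C$. Then $\mathbb P(\mathcal A)\ge\frac12$, so $\mathbb E\rho\le2$. All but $\rho$ of the $M$ calls can be routed with maximum load at most $2C$.

Choose rates $\lambda_\tau$ proportional to the given distribution, with total $2M$. Put $S$ in random order, and make a sequence of $4M$ i.i.d. types by truncating it or adding independent samples. Route each of the four blocks of $M$ calls as above. This gives a packing rule with all capacities $8C$ and
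$$\sum_\tau\lambda_\tau\beta_\tau\le8+\mathbb E(\mathrm{Po}(2M)-4M)^+\le9.$$

Apply Theorem 1.1 with $\varepsilon=1/m$ and all durations equal to 1. Simulate the arrival times in $[0,1)$, and let the real calls supply the types of the first $M$ arrivals. No call ends before time 1, so the accepted calls put load at most $8\kappa C$ on each link.

Route arbitrarily any real call that is lost, or for which no arrival time is left. The expected number of these calls is at most
$$9+\frac{2M}m+\mathbb E(M-\mathrm{Po}(2M))^+\le10+\frac{2M}m.$$
Since $\mathrm{OPT}\ge\max\{1,M/m\}$, this is at most $12\,\mathbb E\,\mathrm{OPT}$. Theorem 1.2 follows. ∎

## 5. Proof of Theorem 1.3

Both parts use the following observation about exponential durations. Suppose that some of the accepted calls are labelled on arrival, and that at most $k$ labelled calls are ever in progress. Then at most $2k$ calls are labelled, on average, in any unit time interval. Indeed, labelled calls depart at rate at most $k$, and at most $k$ remain at the end.

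### 5.1. Dependence on $\varepsilon$

Put
$$I=\lfloor\tfrac14\log_{10}\ln(1/\varepsilon)\rfloor,\qquad a=\lceil C/2\rceil,\qquad\lambda=\frac1{8aI},\qquad n=\lceil\varepsilon^{-4}\rceil.$$
For $1\le j\le I$, let $\lambda_j=\lambda^{10^j}$ and $\rho_j=(2\lambda_j)^{C+1}$. For small $\varepsilon$ we have $\lambda_I^{C+1}\ge\varepsilon$.

The network has $n$ links of capacity $C$, called *leaves*. For each $j$ it also has a link of capacity $\lceil n\rho_j\rceil\le2n\rho_j$, called *hub* $j$. This capacity is at least $\varepsilon^{-3}\ge C$. At each leaf, calls of class $j$ arrive at rate $\lambda_j$ and may use either that leaf or hub $j$.

In the packing rule, each leaf carries up to $C$ of its calls, preferring higher classes. The other calls go to their hubs as far as there is room. Ties are broken at random.

A call of class $j$ is sent to its hub only if its leaf has $C$ other calls of class at least $j$. This has probability at most $(2\lambda_j)^C$. So the demand for hub $j$ has mean at most $n\rho_j$. It is a sum of $n$ independent terms, each of variance at most 1, so its expected excess over the capacity is at most $\sqrt n$. By symmetry, each type of class $j$ has blocking probability at most $1/(\lambda_j\sqrt n)\le\varepsilon$.

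Now take an online algorithm with loss probabilities at most $2\varepsilon$. We show that $\kappa\ge I/2$, and so we may assume that $\kappa\le I$. Fix a unit time interval and a uniformly random leaf. In this interval, on average, at most $4In\rho_j$ calls of class $j$ are routed on the hub, and at most $2\varepsilon n\lambda_j\le n\rho_j$ are lost. Hence the probability that some call of class $j$ at our leaf is not routed on the leaf is at most
$$5I\rho_j\le\lambda_j^{5(C+1)/8}.\tag{5.1}$$
Here we used $\lambda_j^{3/8}\le\lambda^3$ and $5I(2\lambda^3)^2\le1$.

Cut the interval into $aI$ equal slots. Give the first $a$ slots to class 1, the next $a$ to class 2, and so on, and let $j(i)$ be the class of slot $i$. Let $E_i$ be the event that, in each of the first $i$ slots, a call of the slot's class arrives at our leaf, and the first such call lasts for time at least 1 and is routed on the leaf.

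Slot $i$ meets the conditions on arrival and duration with probability
$$e^{-1}\big(1-e^{-\lambda_{j(i)}/(aI)}\big)\ge2\lambda\lambda_{j(i)},$$
independently of $E_{i-1}$. Put $P_i=\prod_{i'\le i}\lambda\lambda_{j(i')}$. Since $\sum_{j'\le j}(10^{j'}+1)\le\frac54\cdot10^j$, we have
$$P_i\ge\lambda_{j(i)}^{5a/4}\ge\lambda_{j(i)}^{5(C+1)/8}.$$
By (5.1) and induction,
$$\mathbb P(E_i)\ge2\lambda\lambda_{j(i)}\,\mathbb P(E_{i-1})-P_i\ge P_i>0.$$
On $E_{aI}$, the leaf carries $aI$ calls at once. Hence $\kappa C\ge aI$, and so $\kappa\ge I/2$. This proves part (a). ∎

### 5.2. Dependence on $L$

Let $k$ be the largest integer with $k^{3k}\le L$, so that $k\sim\ln L/(3\ln\ln L)$. Put $n=k^2$. There are $4k^3$ types, with equal rates adding up to $4k$. A *word* is a sequence $\sigma=(\sigma_1,\dots,\sigma_n)$ of types.

The links are functions from words to $\{1,\dots,n\}$. We require that, for any $k$ distinct words and any $k$ values, some link takes these values at these words. A family of $k^{3k}$ independent uniformly random functions fails this requirement with probability at most
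$$\big(n(4k^3)^n\big)^k\exp(-k^{3k}/n^k)<1.$$
So there is a suitable family of at most $L$ links. For each word $\sigma$ and each $i$, calls of type $\sigma_i$ may use the route
$$r(\sigma,i)=\{f:f(\sigma)=i\}.$$

If $|S|\le n$, the packing rule chooses a word that begins with the types of the calls in $S$, and gives the $i$th call the route $r(\sigma,i)$. These routes are disjoint. If $|S|>n$, it loses all the calls. Thus $\beta_\tau=\mathbb P(\mathrm{Po}(4k)\ge k^2)\le1/L$ for large $L$.

On the other hand, any $k$ routes with distinct words share a link. So an online algorithm with capacities less than $k$ always has fewer than $k$ words in use.

Label an accepted call if its word was not in use when it arrived. Labelled calls in progress have distinct words, so at most $2k$ calls are labelled per unit time on average. Every other accepted call has one of the at most $kn=k^3$ types that occur in the words in use, and such calls arrive at rate at most $k$. So on average at most $3k$ of the $4k$ calls per unit time are accepted. This proves part (b). ∎

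## 6. Concluding remarks

We have determined, up to a constant factor, the worst-case capacity cost of routing without repacking in networks with routes of polylogarithmic length. The reduction in Section 2.1 also covers calls that need several circuits on one link, provided that $L$ counts all the circuits held by a call and that each route fits in the empty network.

For very long routes, a factor $\ln\ln L$ separates Theorems 1.1 and 1.3. Also, our constant $K$ is very large, and Theorem 1.1 does not recover the sharp threshold of [17] for the complete graph.

The algorithm needs to know the traffic. To sample from $x_\tau$, one may simulate $S$, add a call of type $\tau$, apply the packing rule with the calls labelled at random, and read off a route for the added call. When the routes are listed explicitly, the rule that carries the most traffic is given by a linear program. Without any distributional information, and assuming only that calls arrive in random order, the competitive ratio is $\Omega(\sqrt{\ln m})$ even for $L=1$ [10].

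Finally, our algorithm remembers clusters and levels as well as loads. It would be interesting to know whether a rule that depends only on the current loads of the sampled routes can do as well.
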